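\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Pe}{\mathcal{P}}
\newcommand{\Ot}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{Large-time expansions to all orders for a family of fourth-order diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
McCann and Seis diagonalized the formal linearization, at the self-similar solution, of a family of fourth-order equations containing the thin film and quantum drift diffusion equations. They conjectured that its eigenvalues dictate the higher-order asymptotics of the nonlinear flow. We prove this for every exponent $m\ge1$, in every dimension, and for data of any size. Weak solutions exist in this whole range. Each of them has an asymptotic expansion, in relative entropy and in $L^1$, which extends to all orders if the datum has moments of all orders. The number of moments required for a given entropy rate is optimal, and every finite set of expansion coefficients is attained by some solution.
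\end{abstract}

\section{Introduction}

\subsection{Motivation}

This paper describes the large-time behavior of nonnegative solutions of
\begin{equation}\label{u}
\partial_t u+\dv\left(u\grad\left(u^{m-3/2}\Delta u^{m-1/2}\right)\right)=0\qquad\text{in }\R^N,
\end{equation}
where $m\ge1$. {\sc Denzler \& McCann} \cite{DM} introduced this family as the Wasserstein gradient flow of the generalized Fisher information. It joins the quantum drift diffusion equation ($m=1$) to the thin film equation with linear mobility ($m=3/2$).

\medskip

Solutions approach a self-similar profile of Barenblatt type. The sharp leading rate is due to {\sc Carrillo \& Toscani} \cite{CT} for $m=3/2$, $N=1$, and to {\sc Matthes, McCann \& Savar\'e} \cite{MMS} for $1\le m\le3/2$. {\sc Bukal} \cite{Bukal} improved the estimate of \cite{CT} at early and intermediate times. {\sc McCann \& Seis} \cite{MS} found the whole spectrum of the linearization at the profile, extending a computation of {\sc Bernoff \& Witelski} \cite{BW}. Their linearization is formal, and they left the consequences for \eqref{u} as a conjecture.

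To our knowledge, higher-order asymptotics have since been proved only for $m=3/2$ and for small perturbations of the profile. {\sc Gnann} \cite{Gnann} treated one dimension. In any dimension, {\sc Seis} \cite{Seis18} proved well-posedness when $\sqrt u$ is Lipschitz-close to the square root of the profile, and {\sc Seis \& Winkler} \cite{SW} constructed invariant manifolds that these solutions approach to any prescribed order. This work rests on a regularity theory for the free boundary problem. Results for second-order diffusions, such as \cite{Angenent,DKM}, also use smooth dependence on the data. No such theory is available for large solutions of \eqref{u}, and the existence theory itself is incomplete: \cite{MMS} covers $1\le m\le 3/2$, and {\sc Georgiadis \& Spirito} \cite{GS} cover all $m\ge1$, and more, on the one-dimensional torus. For uniqueness when $m=1$, see \cite{Fischer,MSS}.

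\medskip

We prove the conjecture without any regularity theory. The pressure obeys an equation with a polynomial nonlinearity, and the eigenfunctions of \cite{MS} are polynomials. Approximate solutions of any order can therefore be written down by algebra, and their pressures extend smoothly across the free boundary. We compare an arbitrary weak solution with them by means of a weighted relative entropy. This quantity decays as fast as the moments of the datum permit, up to finitely many eigenmodes. Those modes obey almost linear differential equations and can be removed by adjusting the approximate solution.

Several ideas are borrowed. Relative entropy with respect to a smooth or corrected solution goes back to {\sc Dafermos} \cite{Dafermos} and {\sc Yau} \cite{Yau}. Adjusting the reference profile to gain decay is the idea of \cite{DT}. The form of the expansion is that of {\sc Foias \& Saut} \cite{FS} for the Navier--Stokes equations. We also use integral inequalities of {\sc Bernis} type \cite{Bernis}, approximation in entropy variables as in \cite{Jungel}, and topological shooting as in \cite{CMM}.

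\medskip

Subsections \ref{S:res} and \ref{S:lin} introduce weak and approximate solutions. The results are stated in Subsection \ref{S:main} and proved in the rest of Section 2. An appendix contains the chain rule for the entropy and the existence proof.

\subsection{Rescaling and weak solutions}\label{S:res}

Put $\kappa=1+N(m-1)$ and $\alpha=1/(2\kappa+2)$. The entropy density $e$ and two auxiliary functions are
\[
\begin{array}{llll}
e(v)=v\ln v,& g(s)=e^{s-1},&\pi(s)=1&\text{if }m=1,\\[2pt]
e(v)=\frac{v^m}{m-1},& g(s)=\left(\frac{m-1}m s_+\right)^{1/(m-1)},&\pi(s)=\frac{m-1}ms&\text{if }m>1 .
\end{array}
\]
With the pressure $p=e'(v)$ we have $v=g(p)$ and $v^m=\pi(p)v$. The function $g^m$ is the Legendre transform of $e$, and $(g^m)'=g=m\pi g'$. We write $\pi'$ for the constant $(m-1)/m$. The Barenblatt profile is $v_*=g(p_*)$, where $p_*=\frac12(1-|x|^2)$ on all of $\R^N$. Let $M=\int v_*$ and $\Omega=\{v_*>0\}$.

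As in \cite[Subsection 1.2]{MS}, substitute $u(s,x)=Bs^{-N\alpha}v(\alpha\ln s,x/(As^\alpha))$. For suitable constants $A,B$, the function $v$ has mass $M$ and solves the confined equation
\[
\partial_tv+\tfrac1\kappa\dv\left(v\grad\left(m\pi(p)\Delta p+\tfrac12|\grad p|^2\right)\right)=\dv(xv).
\]
A rate $e^{-\nu t}$ for $v$ is thus a rate $s^{-\alpha\nu}$ for $u$. Since $v\grad p=\grad v^m$, the equation has the symmetric form (cf.\ \cite{CT,MMS})
\begin{equation}\label{v}
\partial_tv+\grad^2:\left(v^m\,\B\grad^2p\right)=\dv(xv),\qquad \B A=\tfrac1\kappa\left(A+(m-1)(\tr A)I\right).
\end{equation}
The operator $\B$ is symmetric and positive definite, and $\B I=I$.

Set $y=v^{(3m-2)/4}$. With positive constants $b_i$ depending on $m$,
\begin{equation}\label{y}
v^{(2-m)/4}\grad p=b_1\grad y,\qquad v^{m/2}\grad^2p=b_2\grad^2(y^2)-b_3\grad y\otimes\grad y .
\end{equation}
We call $v\ge0$ {\em admissible} if $(1+|x|^2)v+|e(v)|\in L^1(\R^N)$ and $y^2\in H^2(\R^N)$. In that case $\|\grad y\|_{L^4}^2\le C\|\grad^2(y^2)\|_{L^2}$ by \cite{LV}. We use \eqref{y} to define $\grad p$ and $\grad^2p$ on $\{v>0\}$, and set them to zero elsewhere. Then $\sqrt v\grad p$, $v^{m/2}\grad p$ and $v^{m/2}\grad^2p$ lie in $L^2$, and $v^m\grad p\in W^{1,1}$.

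A {\em weak solution} on $[t_0,\infty)$ is a distributional solution $v\ge0$ of \eqref{v} that is weakly continuous in $L^1$ and satisfies
\[
(1+|x|^2)v+|e(v)|\in L^\infty_{\rm loc}([t_0,\infty);L^1),\qquad y^2\in L^2_{\rm loc}([t_0,\infty);H^2).
\]
This is the regularity that the entropy dissipation provides. No entropy or energy inequality is assumed. The class contains the strong solutions of \cite{CT} and the minimizing movements of \cite{MMS} with finite initial entropy (Lemma \ref{L:MMS}). Testing with cutoffs shows that $\int v$ and $e^t\int xv$ are constant in time.

For any function $\bar p$, the relative entropy is
\[
H(v|\bar p)=\int h(v|\bar p)\,dx,\qquad h(v|\bar p)=e(v)+g(\bar p)^m-\bar pv\ \ge0 .
\]
If $v$ has mass $M$, then $H(v|p_*)=E(v)-E(v_*)$, where $E(v)=\int e(v)+\frac12|x|^2v$.

\subsection{Linearization and approximate solutions}\label{S:lin}

In terms of the pressure, \eqref{v} reads $R[p]=0$, where
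\begin{align*}
R[p]&=\partial_tp+b[p]\cdot\grad p+m\pi(p)\dv b[p],\\
b[p]&=\tfrac1\kappa\grad\left(m\pi(p)\Delta p+\tfrac12|\grad p|^2\right)-x=(\B\grad^2p)\grad p+\pi(p)\dv(\B\grad^2p)-x .
\end{align*}
These expressions make sense whatever the sign of $p$, and $b[p_*]=0$. Expanding gives
\[
R[p_*+\psi]=\partial_t\psi+\Ha_I\psi-Q(\psi),\qquad
\Ha_I=\tfrac1\kappa\left(\Ha_E^2+N(m-1)\Ha_E\right),
\]
where $\Ha_E=-m\pi(p_*)\Delta+x\cdot\grad$. The remainder $Q$ is a sum of quadratic and cubic terms in $\psi$ and its derivatives, with polynomial coefficients. The operator $\Ha_I$ is the displacement Hessian of \cite{MS}.

Let $\omega=g'(p_*)$ in $\Omega$ and $\omega=0$ elsewhere. Then $\Ha_E=-\omega^{-1}\dv(v_*\grad\,\cdot\,)$ is symmetric on the polynomials in $L^2(\omega)$ and does not raise their degree. Hence the polynomials, which are dense in $L^2(\omega)$, have an orthonormal basis $\psi_0,\psi_1,\dots$ of eigenfunctions, $\Ha_I\psi_j=\mu_j\psi_j$. By \cite[Theorem 1]{MS}, which builds on \cite{Seis14}, the eigenvalues $0=\mu_0<1=\mu_1\le\mu_2\le\dots\to\infty$ are the numbers
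\[
\mu_{\ell k}=\frac{\lambda_{\ell k}^2+N(m-1)\lambda_{\ell k}}{\kappa},\qquad\lambda_{\ell k}=\ell+2k+2k\left(k+\ell+\tfrac N2-1\right)(m-1),
\]
with integers $\ell,k\ge0$, and $\ell\le1$ if $N=1$.

Let $\Sigma\subset[1,\infty)$ be the discrete set of finite sums of positive eigenvalues. A series $p_*+\sum_{\sigma\in\Sigma}e^{-\sigma t}P_\sigma(t,x)$ formally solves $R=0$ if
\begin{equation}\label{rec}
(\partial_t-\sigma+\Ha_I)P_\sigma=Q_\sigma,
\end{equation}
where $Q_\sigma$ is the coefficient of $e^{-\sigma t}$ in $Q$. It involves only those $P_{\sigma'}$ with $\sigma'\le\sigma-1$. In the basis $\psi_j$, the system \eqref{rec} consists of equations $\dot f+(\mu_j-\sigma)f=$ polynomial. So for given real numbers $c_j$ there are unique polynomials $P_\sigma(t,x)$ that solve \eqref{rec} and satisfy
\[
\int P_\sigma(0,x)\psi_j\,\omega\,dx=c_j\qquad\text{whenever }\mu_j=\sigma .
\]
Fix a smooth radial cutoff $0\le\chi\le1$ that equals one on $B_1$ and is supported in $B_2$, and put $\chi_t=\chi(\cdot/t)$. For $\Lambda>1$, the {\em reference pressure of order $\Lambda$} with coefficients $(c_j)_{0<\mu_j<\Lambda}$ and its density are
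\begin{equation}\label{ref}
\bar p=p_*+\chi_t\sum_{\sigma\in\Sigma,\ \sigma<\Lambda}e^{-\sigma t}P_\sigma(t,x),\qquad \bar v=g(\bar p).
\end{equation}
We write $\Ot(F)$ for a quantity bounded by $Ct^CF$ for large $t$. By construction, $\bar p-p_*$ and $R[\bar p]$ are supported in $B_{2t}$ and are $\Ot(e^{-t})$ together with their derivatives. Moreover,
\begin{equation}\label{resid}
R[\bar p]=\Ot(e^{-\Lambda t})\qquad\text{in }B_t .
\end{equation}

\section{Rigorous asymptotic analysis}

\subsection{Main results}\label{S:main}

Throughout, $m\ge1$ and $N\ge1$ are arbitrary.

\begin{theorem}\label{T1}
Let $v_0\ge0$ have mass $M$, let $\Lambda>1$ and $w=(1+|x|)^{2\Lambda-2}$, and assume that
\begin{equation}\label{mom}
\int w\left(|x|^2v_0+e(v_0)_+\right)dx<\infty .
\end{equation}
Then a weak solution with $v(t_0)=v_0$ exists. For every such solution there are unique coefficients $(c_j)_{0<\mu_j<\Lambda}$ whose reference pressure \eqref{ref} satisfies, for all $\nu<\Lambda$,
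\begin{multline}\label{main}
\|v(t)-\bar v(t)\|_{L^1}^2+\int w\,h(v(t)|\bar p(t))\,dx\\
+\int_t^\infty\!\!\int w\left(v|\grad(p-\bar p)|^2+v^m|\grad^2(p-\bar p)|^2\right)dx\,ds=O(e^{-2\nu t}).
\end{multline}
If \eqref{mom} holds for all $\Lambda$, then the $c_j$ do not depend on $\Lambda$, and $v$ has an expansion to all orders.
\end{theorem}

The last case includes all compactly supported data of finite entropy. The next theorem shows that no mode is superfluous and that the exponent in \eqref{mom} cannot be lowered.

\begin{theorem}\label{T2}
Let $\Lambda>1$.

{\rm(a)} Any real numbers $(c_j)_{0<\mu_j<\Lambda}$ are the coefficients of a weak solution of mass $M$, on some interval $[T,\infty)$, whose datum satisfies \eqref{mom} for every exponent.

{\rm(b)} Let $v_0$ be bounded, of mass $M$, and a positive multiple of $|x|^{-N-2\Lambda}$ for large $|x|$, so that \eqref{mom} holds for all exponents below $\Lambda$. Then $e^{2\nu t}H(v|\bar p)\to\infty$ for every $\nu>\Lambda$, every weak solution with this datum, and every reference pressure of any order.
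\end{theorem}

In particular, the exponential decay rates of the nonlinear equation are exactly the eigenvalues found in \cite{MS}.

\begin{cor}\label{C}
Let $v$ be a weak solution of mass $M$ whose datum satisfies \eqref{mom} for all $\Lambda$. Either $E(v)-E(v_*)$ decays faster than every exponential, or there are $\mu>0$ and a polynomial $\psi\ne0$ with $\Ha_I\psi=\mu\psi$ such that
\[
e^{\mu t}(v-v_*)\to\omega\psi\ \text{ in }L^1,\qquad e^{2\mu t}\left(E(v)-E(v_*)\right)\to\tfrac12\int\psi^2\omega\,dx .
\]
Every such pair $(\mu,\psi)$ occurs. If $\int xv_0=0$, then $\mu\ge2+2/\kappa$ for $N\ge2$, and $\mu\ge2\kappa+2$ for $N=1$.
\end{cor}

For $m=3/2$, the rates for centered data are those obtained in \cite{SW} near the profile.

Powers of $t$ do occur in the expansion. Take $m=N=1$, so that $\mu_j=j^2$, and $c_1=c_2=0$. If $P_9=ax^3+\dots$ and $P_{16}=a'x^4+\dots$, then the terms $(\psi')^2+2x\psi'\psi''$ of $Q$ give $Q_{25}=144aa'x^5+\dots$. Because $3^2+4^2=5^2$, the polynomial $P_{25}$ contains $144aa'\,tx^5$. By Theorem \ref{T2}(a), some solutions of \eqref{u} therefore carry logarithmic corrections.

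Our norms are weaker than those of the perturbative theory \cite{Seis18,SW}. We do not prove uniqueness of weak solutions or convergence of the free boundary, and we do not decide whether the first alternative in Corollary \ref{C} forces $v=v_*$.

\subsection{A relative entropy identity}

From now on $\bar p$ is either $p_*$ or a fixed reference pressure at a large time. We abbreviate
\[
q=p-\bar p,\quad h=h(v|\bar p),\quad\bar\pi=\pi(\bar p),\quad S=\B\grad^2\bar p,\quad b=b[\bar p],\quad R=R[\bar p].
\]
The quantities $S+I$ and $b$ are supported in $B_{2t}$ and are $\Ot(e^{-t})$, along with their derivatives. For a weight $w$, put
\[
H_w=\int wh,\qquad D_w=\int w\left(v|\grad q|^2+v^m\,\B\grad^2q:\grad^2q\right).
\]
We omit the index if $w=1$. The amplitudes of the modes are
\[
a_j=\int\chi_t\psi_j\,(v-\bar v)\,dx,\qquad j\ge0 .
\]

Let $G=\int_{\bar p}^p(s-\bar p)g(s)\,ds\ge0$. Direct computation gives
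\begin{gather}
vq=h+v^m-\bar v^m,\qquad v^m-\bar v^m=m\bar\pi(v-\bar v)+(m-1)h,\label{alg}\\
\grad G=vq\grad q+h\grad\bar p .\label{G}
\end{gather}
Since $v\grad q=\grad(v^m-\bar v^m)-(v-\bar v)\grad\bar p$, every smooth compactly supported vector field $X$ satisfies
\begin{equation}\label{ibp1}
\int v\grad q\cdot X=-\int(v-\bar v)\left(m\bar\pi\dv X+\grad\bar p\cdot X\right)-(m-1)\int h\dv X .
\end{equation}
Next let $Y$ be a smooth symmetric matrix field and $\zeta$ a smooth function or a smooth multiple of $q$, one of them compactly supported. Since $v^m=(\bar\pi+\pi'q)v$,
\begin{equation}\label{ibp2}
-\int v^mY:\grad^2\zeta=\int v\left(Y\grad\bar p+\bar\pi\dv Y+Y\grad q+\pi'q\dv Y\right)\cdot\grad\zeta .
\end{equation}
With $Y=S$, the weak form of \eqref{v} becomes
\begin{align}
\langle\partial_tv,\zeta\rangle&:=-\int v^m\,\B\grad^2p:\grad^2\zeta-\int vx\cdot\grad\zeta\notag\\
&=-\int v^m\,\B\grad^2q:\grad^2\zeta+\int v\left(b+S\grad q+\pi'q\dv S\right)\cdot\grad\zeta .\label{weak}
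\end{align}

\begin{lemma}\label{L:id}
For every weak solution and every $w\in C_c^\infty(\R^N)$,
\begin{align*}
\frac d{dt}H_w={}&-\int v^m\,\B\grad^2q:\grad^2(wq)+\int v\left(S\grad q+\pi'q\dv S\right)\cdot\grad(wq)\\
&+\int h\left(b\cdot\grad w-(m-1)w\dv b\right)-\int wR\,(v-\bar v).
\end{align*}
\end{lemma}

\begin{proof}
By Proposition \ref{P:chain} of the appendix, $\frac d{dt}H_w=\langle\partial_tv,wq\rangle-\int w\,\partial_t\bar p\,(v-\bar v)$. Insert \eqref{weak}. Using \eqref{ibp1} with $X=wb$, and $vq=mh+m\bar\pi(v-\bar v)$, we find
\[
\int vb\cdot\grad(wq)=\int h\left(b\cdot\grad w-(m-1)w\dv b\right)-\int w(v-\bar v)\left(b\cdot\grad\bar p+m\bar\pi\dv b\right).
\]
The last bracket equals $R-\partial_t\bar p$.
\end{proof}

\subsection{Functional inequalities}

In this subsection $v$ is any admissible function. Constants may depend on $\bar p$ and on an upper bound for $\int v$.

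We start with some elementary facts. If $\|\phi\|_{C^2}$ is small, then
\begin{equation}\label{omega}
\left|\int\varphi\left(g'(p_*+\phi)-\omega\right)dx\right|\le C\|\varphi\|_{C^1}\|\phi\|_{C^2}.
\end{equation}
This is clear for $m=1$. For $m>1$ it is clear if $\varphi$ is supported in $B_{3/4}$. If $\varphi$ is supported in $\{|x|>1/2\}$, use $p_*+\phi$ as the radial coordinate and the local integrability of $g'$.

Fenchel's inequality $(\bar p+\varphi)v\le e(v)+g(\bar p+\varphi)^m$ gives
\begin{equation}\label{fen}
\varphi\,(v-\bar v)\le h+\varphi^2\int_0^1(1-s)\,g'(\bar p+s\varphi)\,ds .
\end{equation}
It also gives
\begin{equation}\label{fen2}
|v-\bar v|\le h+g(\bar p+1),\qquad\tfrac18|x|^2v\le h+g\left(\bar p+\tfrac18|x|^2\right)^m .
\end{equation}
In particular, $H$ controls $\int(1+|x|^2)v+|e(v)|$. Let $\varphi$ in \eqref{fen} be a small multiple of $\sqrt H\,{\rm sign}(v-\bar v)$. With \eqref{omega} and \eqref{fen2} we obtain
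\begin{equation}\label{L1}
\|v-\bar v\|_{L^1}\le C\sqrt H\quad\text{if }H\le1,\qquad\int_{|x|\ge t}|v-\bar v|\le H+Ce^{-t^2/4}.
\end{equation}

Pointwise, we have
\begin{equation}\label{pw}
G+vq^2\le C(p+|\bar p|)h\quad\text{if }m>1,\qquad G=h,\quad vq^2\le(C+q_+)h\quad\text{if }m=1 .
\end{equation}
For $m=1$ this follows from $h=\bar v(qe^q-e^q+1)$. For $m>1$ both sides are homogeneous of the same degree in $(p,\bar p)$, so we may assume $p+|\bar p|=1$. If $\bar p\le0$, then $2G\le vq^2\le mqh$. If $\bar p\ge0$, then $h$ vanishes only at $p=\bar p$, and to exactly second order.

Fix $K\ge2$ so large that $q>0$ and $h\ge c\,(v^m+(1+|x|^2)v)$ on $\{v>K\}$. There $G\le vq^2$, so \eqref{pw} implies
\begin{equation}\label{pw2}
G+vq^2\le C(1+|x|^2)h+Cvp^2\one_{v>K}.
\end{equation}

If $L\ge0$ and $W^{1/4}$ is bounded and Lipschitz, then
\begin{equation}\label{bernis}
\int_{v>L}W|\grad y|^4\le C\int_{v>L}\left(Wv^m|\grad^2p|^2+|\grad W^{1/4}|^4y^4\right).
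\end{equation}
To see this, integrate the divergence of $W(v-L)_+|\grad p|^2\grad p$. By \eqref{y}, the derivative of $(v-L)_+$ produces a positive multiple of the left side. The other terms are bounded by $CW|\grad y|^2v^{m/2}|\grad^2p|+C|\grad W|\,y|\grad y|^3$ on $\{v>L\}$, and Young's inequality applies. The integration is justified by inserting a factor $\vartheta_\delta(v)$. Here and below, $\vartheta_\delta\in C_c^\infty(0,\infty)$ increases to one as $\delta\downarrow0$ and satisfies $|s\vartheta_\delta'(s)|\le C$.

Finally, on cubes $Z$ of a fixed size, the Gagliardo--Nirenberg inequality gives, for $f\ge0$ and $\eta>0$,
\begin{equation}\label{cube}
\int_Zf^4\le\eta\int_Z|\grad f|^4+C_\eta\left(\int_Zf^{4/(3m-2)}\right)^{3m-2}.
\end{equation}

In the next two lemmas $w>0$ satisfies $|\grad w|\le C_0w$, so that it is comparable to a constant on each unit cube. Constants depend on $w$ only through $C_0$. Replacing $w$ by $\min\{w,n\}$, we may assume in the proofs that $w$ is bounded.

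\begin{lemma}\label{L:big}
We have $\int_{v>K}w\left(y^4+|\grad y|^4+vp^2\right)\le C(H_w+D_w)$. Consequently,
\begin{equation}\label{vq}
\int_{B_r}\left(G+vq^2\right)\le Cr^2(H+D)\qquad\text{for }r\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\grad^2\bar p$ is bounded and $v^m\le Ch$ on $\{v>K\}$, estimate \eqref{bernis} gives
\[
\int_{v>K}w|\grad y|^4\le C(H_w+D_w)+C\int_{v>K}wy^4 .
\]
Let $f=(y-K^{(3m-2)/4})_+$, so that $y^4\le C(f^4+h)$ on $\{v>K\}$. For this $f$, the last term in \eqref{cube} is at most $C_\eta\int_{Z\cap\{v>K\}}v\le C_\eta\int_Zh$, because the mass is bounded. Summing over unit cubes with $\eta$ small bounds the terms $y^4$ and $|\grad y|^4$.

For $m>1$ we have $vp^2\le Cy^4$ on $\{v>K\}$. For $m=1$ we have $vp^2\le C(h+f^{4+16/N})$ there, and $\int_Zf^{4+16/N}\le C\|f\|_{L^4(Z)}^{16/N}\|f\|^4_{W^{1,4}(Z)}$ with $\|f\|_{L^4}$ bounded. Estimate \eqref{vq} follows from \eqref{pw2}.
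\end{proof}

Derivatives of the weight will produce the error term
\[
\E=\int_{|x|\ge\rho}w\left(\frac{v^m|\grad q|^2+G+V}{|x|^2}+\frac{v^mq^2}{|x|^4}\right),\qquad
V=\begin{cases}h+vp^2\one_{v>K}&\text{if }m=1,\\ vp^2&\text{if }m>1.\end{cases}
\]

\begin{lemma}\label{L:err}
If $m=1$, then $\E\le C\rho^{-2}(H_w+D_w)$ with $C$ independent of $\rho\ge2$. If $m>1$ and $\rho>1$ is fixed, then for all $\eta>0$
\[
\E\le\eta(H_w+D_w)+C_\eta H^{3m-3}H_w .
\]
\end{lemma}

\begin{proof}
The case $m=1$ follows from \eqref{pw2} and Lemma \ref{L:big}.

Let $m>1$ and $1<\rho_0<\rho_1<\rho$. On $\{|x|>\rho_0\}$ we have $\bar p\le-c$, hence $h\ge c(v+v^m)$ and $G\le qv^m$. Since $v^{2m-1}\le v^m+y^4$,
\[
\E\le C\int_{|x|\ge\rho}w\left(v^m+y^4+y^2|\grad y|^2\right).
\]
We have $y^4\le Cv$ on $\{v\le K\}$, so Lemma \ref{L:big} gives $\int_{|x|>\rho_0}wy^4\le C(H_w+D_w)$. Apply \eqref{bernis} with $L=0$ and with $W$ equal to $w$ times the fourth power of a cutoff between $\rho_0$ and $\rho_1$. This yields
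\[
\int_{|x|>\rho_1}w|\grad y|^4\le C(H_w+D_w).
\]
Cover $\{|x|\ge\rho\}$ by small congruent nonoverlapping cubes inside $\{|x|>\rho_1\}$. On each of them $(\int_Zv)^{3m-2}\le CH^{3m-3}\int_Zh$. Thus \eqref{cube} with $f=y$ bounds $\int_{|x|\ge\rho}wy^4$ by an expression of the asserted form. The other two terms follow from $v^m\le\eta v+C_\eta y^4$ and $y^2|\grad y|^2\le\eta|\grad y|^4+C_\eta y^4$.
\end{proof}

The next lemma is the nonlinear counterpart of the discreteness of the spectrum.

\begin{lemma}\label{L:core}
Let $\eta>0$, and if $m=1$ let $\rho'>0$ be given. There are $J$, $T$ and, if $m>1$, a radius $\rho'\in(1,2)$ such that
\[
\int_{B_{\rho'}}h\le\eta(H+D)+J\sum_{j\le J}a_j^2
\]
for all $t\ge T$ and all admissible $v$ with $H\le e^{-t}$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $v_n$ at times $t_n\ge n$, with $J=n$, and with $\rho'=1+1/n$ if $m>1$. Put $\eps_n^2=H_n+D_n$ and $\sigma_n=(v_n-\bar v_n)/\eps_n$. Then $0<\eta\eps_n^2<e^{-t_n}$, and $\int\chi_{t_n}\psi\,\sigma_n\to0$ for every polynomial $\psi$. We pass to subsequences freely.

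{\em Step 1: weak convergence.} Let $\phi\in C_c^\infty(\Omega)$, let $\psi$ be a polynomial, and let $\delta>0$. Integrate \eqref{fen} with $\varphi=\pm\delta^{-1}\eps_n\chi_{t_n}(\phi-\psi)$ and use \eqref{omega}. This gives
\[
\limsup_n\left|\int\phi\,\sigma_n\right|\le\delta+\frac1{2\delta}\int(\phi-\psi)^2\omega .
\]
Polynomials are dense in $L^2(\omega)$, so $\int\phi\,\sigma_n\to0$.

{\em Step 2: the interior.} On a ball $\Omega'\Subset\Omega$, the density $\bar v$ is bounded above and below. Let $f=v^{m-1/2}-\bar v^{m-1/2}$. Its gradient is a multiple of $\sqrt v\grad q+(\sqrt v-\sqrt{\bar v})\grad\bar p$, so
\[
|\grad f|^2+f^2\le C\left(v|\grad q|^2+h+vp^2\one_{v>K}\right)\qquad\text{in }\Omega'.
\]
By Lemma \ref{L:big}, $f_n/\eps_n$ is bounded in $H^1(\Omega')$. It therefore converges in $L^r(\Omega')$ for some $r>2$. Since $v-\bar v=(m-\frac12)^{-1}\bar v^{3/2-m}f+O(f^2)$, Step 1 shows that the limit is zero. As $h\le C(f^2+|f|^r)$, we get $\eps_n^{-2}\int_{\Omega'}h_n\to0$. For $m=1$ this is a contradiction.

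{\em Step 3: the free boundary.} Let $m>1$, and let $\mathfrak h$ be the weak limit of the measures $\eps_n^{-2}h_n\,dx$ on $B_2$. By Step 2, $\mathfrak h(B_1)=0$, and so $\mathfrak h(\partial B_1)\ge\eta$.

By \eqref{G} and \eqref{vq}, $G_n/\eps_n^2$ is bounded in $W^{1,1}(B_2)$, hence equi-integrable. For $\tau>0$, the set $\{p>2|\bar p|+\tau\}$ has measure at most $C_\tau H$, and on it $ph\le CG$ by homogeneity. Using \eqref{pw} on this set and on its complement, and letting $\tau\downarrow0$, we obtain for compact $A\subset B_2$
\[
\limsup_n\eps_n^{-2}\int_A\left(G_n+v_nq_n^2\right)\le C\int_A|p_*|\,d\mathfrak h .
\]
Let $A=\{||x|-1|\le\delta\}$. The right side is then at most $C\delta\,\mathfrak h(A\setminus\partial B_1)$. Choose a cutoff $\zeta$ supported in $A$ with $\zeta=1$ on $\partial B_1$ and $|\grad\zeta|\le C/\delta$. By \eqref{G},
\[
-\int\zeta h\,x\cdot\grad\bar p=\int G\dv(\zeta x)+\int\zeta\,vq\,x\cdot\grad q .
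\]
Divide by $\eps_n^2$, use the Cauchy--Schwarz inequality in the last term, and let $n\to\infty$. We get $\mathfrak h(\partial B_1)\le C\,\mathfrak h(A\setminus\partial B_1)+C\sqrt\delta$. The right side tends to zero with $\delta$, a contradiction.
\end{proof}

\subsection{Evolution of the entropy and of the modes}

Fix a reference pressure of order $\Lambda$, and let $v$ be a weak solution whose datum satisfies \eqref{mom}. Its mass need not be $M$. The constants in the next two propositions do not depend on $v$.

\begin{prop}\label{P:ent}
Let $0<\nu<\Lambda$. There are a weight $w\ge1$ comparable to $(1+|x|)^{2\Lambda-2}$ and constants $\eta>0$, $C$, $J$, $T$ such that $H_w$ is locally absolutely continuous and
\[
\frac d{dt}H_w+2\nu H_w+\eta D_w\le C\sum_{j\le J}a_j^2+e^{-2\nu t}
\]
at almost every time $t\ge T$ at which $H\le e^{-t}$.
\end{prop}

\begin{proof}
Let $k=2\Lambda-2$. We use radii $\rho'=2\rho\ge4$ if $m=1$, and $\rho=(1+\rho')/2$ with $1<\rho'<2$ if $m>1$. Let $0\le\phi\le1$ be smooth and radial, zero on $B_\rho$ and one outside $B_{\rho'}$. For $m=1$ take $\phi=1-\chi_\rho$. Define the radial weight $w$ by
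\[
w(0)=1,\qquad x\cdot\grad w=k\phi w .
\]
Then $w\le2^k$ on $B_{\rho'}$, and $|\grad^iw|\le C|x|^{-i}w\one_{|x|\ge\rho}$ for $i=1,2$. If $m=1$, this $C$ does not depend on $\rho$.

{\em Step 1: the weighted identity.} We denote by $\Pe$ any sum of terms that contain $S+I$, $\dv S$, $b$, $R$ or $\grad(\bar p-p_*)$. Such terms vanish if $\bar p=p_*$, and in general they are supported in $B_{2t}$. If $H\le1$, then \eqref{resid}, \eqref{L1} and \eqref{vq} give
\[
|\Pe|\le\Ot(e^{-t})(H+D)+\Ot(e^{-\Lambda t})(\sqrt H+e^{-\Lambda t})\le o(1)(H+D)+\Ot(e^{-2\Lambda t}).
\]
In Lemma \ref{L:id}, rewrite $-\int vq\grad q\cdot\grad w$ by means of \eqref{G}. The result is
\begin{equation}\label{wid}
\frac d{dt}H_w=-D_w-\int h\,x\cdot\grad w+\int G\Delta w-\int v^m\,\B\grad^2q:\left(2\grad w\otimes\grad q+q\grad^2w\right)+\Pe .
\end{equation}
This holds at first for compactly supported weights. Apply it to $w\chi_n$ and use Lemma \ref{L:err} and dominated convergence. It then holds for $w$, provided that $H_w$ is locally bounded and $D_w$ is locally integrable in time. By Young's inequality,
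\begin{equation}\label{I}
\frac d{dt}H_w+\frac12\int wv|\grad q|^2+\frac12D_w+\int h\,x\cdot\grad w\le C\E+\Pe .
\end{equation}

The proviso holds for the bounded weights $w_n\uparrow w$ obtained by replacing $\phi$ with $\phi\chi_n$. Take $\bar p=p_*$, and $\rho$ large if $m=1$. Then \eqref{I} and Lemma \ref{L:err} give $\frac d{dt}H_{w_n}+\frac14D_{w_n}\le CH_{w_n}$ on bounded time intervals, uniformly in $n$. By \eqref{mom} and Gronwall's lemma, the proviso holds for $w$. It is unaffected by a change of $\rho$ or of $\bar p$. Taking $w=1$ in \eqref{wid}, we also record that
\begin{equation}\label{diss}
\frac d{dt}H=-D\qquad\text{if }\bar p=p_* .
\end{equation}

{\em Step 2: a Hardy inequality.} Let $0<\eta<1/2$. On $\{|x|\ge\rho\}$ we have $-|x|^2/2\le\bar p<0$, and
\[
vq^2\le\tfrac{1+\eta}2|x|^2h+C_\eta V .
\]
If $m>1$ or $v>K$, this follows from $q^2\le(1+\eta)\bar p^2+C_\eta p^2$ and $v|\bar p|\le h$. In the remaining case it follows from \eqref{pw}. Testing \eqref{G} with $\phi wx/|x|^2$ gives
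\[
\int\phi wh\le\frac14\int wv|\grad q|^2+\int\phi w\frac{vq^2}{|x|^2}+C\E+\Pe .
\]
Combining the two estimates, we obtain
\begin{equation}\label{II}
2(1-\eta)\int\phi wh\le\int wv|\grad q|^2+C_\eta\E+\Pe .
\end{equation}

{\em Step 3: choice of the constants.} Fix $\eta$ with $k+2(1-\eta)^2\ge2\nu+\eta$. Add $1-\eta$ times \eqref{II} to \eqref{I}. Since $\int h\,x\cdot\grad w=k\int\phi wh$, we find
\[
\frac d{dt}H_w+2\nu H_w+\eta(H_w+D_w)\le C_\eta\E+\Pe+2^{k+1}\Lambda\int_{B_{\rho'}}h .
\]
If $m=1$, choose $\rho$ so large that $C_\eta\E\le\frac\eta6(H_w+D_w)$, by Lemma \ref{L:err}. Then Lemma \ref{L:core} bounds the last term by $\frac\eta6(H+D)+C\sum_{j\le J}a_j^2$. If $m>1$, first obtain this bound from Lemma \ref{L:core}, which fixes $\rho'$. Then Lemma \ref{L:err} and $H\le e^{-t}$ give $C_\eta\E\le\frac\eta6(H_w+D_w)$ for large $t$. In both cases $|\Pe|\le\frac\eta6(H+D)+e^{-2\nu t}$ for large $t$. The claim follows with $\eta/2$ in place of $\eta$.
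\end{proof}

\begin{prop}\label{P:mode}
For each $j\ge0$, at almost every large time at which $H\le1$,
\[
r_j:=\dot a_j+\mu_ja_j=\Ot\left(H+D+e^{-t}\sqrt H+e^{-\Lambda t}\right).
\]
\end{prop}

\begin{proof}
Let $\zeta=\chi_t\psi_j$ and $Y=\B\grad^2\zeta$. We have $\partial_t\bar v+\dv(\bar vb)=g'(\bar p)R$. Combining this with \eqref{weak}, and with \eqref{ibp2} for the function $q$, we get
\begin{align*}
\dot a_j={}&\int v\grad q\cdot X+\int v\grad q\cdot\left(Y\grad q+\pi'q\dv Y\right)+\pi'\int vq\,\dv S\cdot\grad\zeta\\
&+\int(v-\bar v)(\partial_t\zeta+b\cdot\grad\zeta)-\int\zeta g'(\bar p)R,
\end{align*}
where $X=Y\grad\bar p+\bar\pi\dv Y+S\grad\zeta$. The second integral is $\Ot(H+D)$ by \eqref{vq}. The third is $\Ot(e^{-t}\sqrt H)$ by \eqref{alg} and \eqref{L1}. Since $\partial_t\zeta$ vanishes in $B_t$, the fourth is $\Ot(H+e^{-t}\sqrt H+e^{-\Lambda t})$ by \eqref{L1}. The fifth is $\Ot(e^{-\Lambda t})$ by \eqref{resid} and \eqref{omega}. Finally,
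\[
X=-\tfrac1\kappa\grad\left(\Ha_E\zeta+N(m-1)\zeta\right)+\Ot(e^{-t})\qquad\text{in }C^1 .
\]
By \eqref{ibp1}, the first integral is $-\int(v-\bar v)\Ha_I\zeta+\Ot(H+e^{-t}\sqrt H)$. In $B_t$ we have $\Ha_I\zeta=\mu_j\zeta$, and outside $B_t$ we use \eqref{L1} again.
\end{proof}

\subsection{Derivation of the expansion}

We need two formulas for a change of reference. First, for any $p_1$ and $p_2$,
\begin{equation}\label{three}
\begin{gathered}
h(v|p_1)=h(v|p_2)+h(g(p_2)|p_1)+(p_2-p_1)(v-g(p_2)),\\
h(g(p_2)|p_1)=(p_2-p_1)^2\int_0^1s\,g'(p_1+s(p_2-p_1))\,ds .
\end{gathered}
\end{equation}
Second, suppose that two sets of coefficients $c$ and $c'$ agree for $\mu_j<\nu$, where $\nu\ge1$. Extend them by zero to the remaining indices. Then $Q_\sigma=Q_\sigma'$ in \eqref{rec} for $\sigma<\nu+1$, so
\[
\bar p'-\bar p=\chi_t\sum_j(c_j'-c_j)e^{-\mu_jt}\psi_j+\Ot(e^{-(\nu+1)t}).
\]
By \eqref{omega} and orthonormality,
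\begin{equation}\label{update}
\int\chi_t\psi_j(\bar v'-\bar v)=(c_j'-c_j)e^{-\mu_jt}+\Ot(e^{-(\nu+1)t})\qquad\text{for all }j\ge0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Existence is Proposition \ref{P:ex} of the appendix. Let $v$ be any weak solution with the given datum. The generalized logarithmic Sobolev inequality \cite{Gross,Otto,DD} states that $2H(v|p_*)\le\int v|\grad(p-p_*)|^2$ for densities of mass $M$. Together with \eqref{diss}, it shows that
\begin{equation}\label{ind}
H(t)+\int_t^\infty D\,ds=O(e^{-2\nu t})
\end{equation}
holds for $\nu=1$ and $c=0$. By \eqref{three}, \eqref{omega} and \eqref{L1}, it follows that $H(v|\bar p)=\Ot(e^{-2t})$ for every reference pressure. Hence both propositions apply at large times, whatever the coefficients.

Suppose that \eqref{ind} holds for some $\nu\in[1,\Lambda)$ and some $c$, and let $\nu<\nu'<\min\{\nu+1,\Lambda\}$. As $2\nu\ge\nu+1$, Proposition \ref{P:mode} gives $\int^\infty e^{\nu't}|r_j|\,dt<\infty$. Therefore
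\[
a_j=\gamma_je^{-\mu_jt}+O(e^{-\nu't})\qquad\text{for all }j\ge0,
\]
with constants $\gamma_j$ that we take to be zero if $\mu_j\ge\nu'$. They also vanish if $\mu_j<\nu$, because $a_j=\Ot(e^{-\nu t})$ by \eqref{L1}. Set $c_j'=c_j+\gamma_j$. By \eqref{update}, the amplitudes relative to $\bar p'$ satisfy $a_j'=O(e^{-\nu't})$ for every $j$. Now apply Proposition \ref{P:ent} to $\bar p'$ with an exponent in $(\nu',\Lambda)$. Integrating it gives
\[
H_w(t)+\int_t^\infty D_w\,ds=O(e^{-2\nu't})
\]
relative to $\bar p'$. In particular, \eqref{ind} holds for $\nu'$ and $c'$.

Finitely many such steps reach any exponent below $\Lambda$. The coefficients no longer change once $\nu$ exceeds all eigenvalues below $\Lambda$. With \eqref{L1}, this proves \eqref{main}.

If $c\ne c'$, apply \eqref{update} with $\nu$ equal to the smallest eigenvalue $\mu_j$ at which they differ. It shows that $\bar v$ and $\bar v'$ cannot both approximate $v$ in $L^1$ at a rate larger than $\mu_j$. This proves uniqueness. It also proves independence of $\Lambda$, because the terms with $\sigma\ge\Lambda$ change $\bar v$ by $\Ot(e^{-\Lambda t})$ in $L^1$.
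\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{T2}(a)]
Let $\bar p$ be the reference pressure with the given coefficients. Choose $1<\nu<\nu'<\Lambda$ such that $\nu$ exceeds all eigenvalues below $\Lambda$. Call $j\ge0$ {\em low} if $\mu_j<\nu$. All other indices have $\mu_j>\nu$. Take $w$ and $J$ from Proposition \ref{P:ent} with exponent $\nu'$, and enlarge $J$ so that $j\le J$ for all low $j$. Put
\[
z(t)=e^{\nu t}(a_j(t))_{j\text{ low}},\qquad A={\rm diag}(\nu-\mu_j)_{j\text{ low}}>0 .
\]
For $|\xi|\le1$, consider the data
\[
v^\xi=g\Big(\bar p(T)+e^{-\nu T}\chi_T\sum_{j\text{ low}}\xi_j\psi_j\Big)
\]
at time $T$. Below, $o(1)$ refers to $T\to\infty$. By \eqref{omega} and \eqref{three}, we have $z(T)=\xi+o(1)$ and $H_w(T)\le Ce^{-2\nu T}$. For the other $j\le J$, we have $e^{\nu T}a_j(T)=o(1)$.

{\em Step 1: an a priori estimate.} Let $v$ be a weak solution with datum $v^\xi$, and suppose that $|z|\le2$ on $[T,\tau]$. We claim that, for large $T$,
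\begin{equation}\label{tube}
H_w\le Ce^{-2\nu t}\ \text{ on }[T,\tau],\qquad|z(T)-\xi|+\int_T^\tau|\dot z-Az|\,dt\le\tfrac14 .
\end{equation}
Consider the maximal initial subinterval on which $H\le e^{-t}$ and $|a_j|\le3e^{-\nu t}$ for all $j\le J$. There, Proposition \ref{P:ent} bounds $H_w$, and the integrals of $D$ over unit intervals, by $Ce^{-2\nu t}$ with $C$ independent of $T$. Proposition \ref{P:mode} then gives $\int e^{\nu t}|r_j|\,dt=o(1)$ for $j\le J$. If $j$ is not low, it follows that $e^{\nu t}a_j=o(1)$. So the defining inequalities are strict, the subinterval is all of $[T,\tau]$, and \eqref{tube} holds. We fix such a $T$.

{\em Step 2: shooting.} Weak solutions are not known to be unique, so we use the approximations $v_n[v^\xi]$ of Proposition \ref{P:ex}. Their vectors $z_n^\xi(t)$ are continuous in $(t,\xi)$. Fix $L>0$. For large $n$ we have $|z_n^\xi(T)|<2$ for all $\xi$, and we define $\tau_n(\xi)\le T+2L$ by
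\[
\max_{[T,\tau_n]}|z_n^\xi|+\frac{\tau_n-T}L=2 .
\]
The left side is strictly increasing in $\tau_n$, so $\tau_n$ is continuous in $\xi$. Let
\[
\Theta_n(\xi)=\xi-e^{-(\tau_n-T)A}z_n^\xi(\tau_n).
\]
Any sequence $\xi_n$ has a subsequence along which $\xi_n$ and $\tau_n$ converge, and $z_n^{\xi_n}$ converges locally uniformly to the vector $z$ of a weak solution. That solution satisfies $|z|\le2$ up to the limiting time $\tau$. By \eqref{tube} and Duhamel's formula, $\lim|\Theta_n(\xi_n)|\le1/4$.

Hence, for large $n$, $\Theta_n$ maps the closed unit ball into itself. By Brouwer's theorem it has a fixed point $\xi_n$, which means that $z_n^{\xi_n}(\tau_n)=0$. For these points the limit satisfies $z(\tau)=0$. Integrating backward with \eqref{tube} gives $|z|\le1/4$ on $[T,\tau]$, and so $\tau>T+L$.

Thus for every $L$ there are arbitrarily large $n$ with $|z_n^{\xi_n}|\le1$ on $[T,T+L]$. A diagonal sequence yields a weak solution with $|z|\le1$ for all $t\ge T$. By \eqref{tube} and \eqref{L1}, $\|v-\bar v\|_{L^1}=O(e^{-\nu t})$. Its mass is therefore $M$. By the uniqueness argument in the proof of Theorem \ref{T1}, its coefficients are the given ones.
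\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b)]
Let $t_0=0$, $\delta>0$, $1<\nu<\Lambda'<\Lambda$ and $w=(1+|x|)^{2\Lambda'-2}$. Compute $H_w$ and $D_w$ relative to the reference pressure of order $\Lambda'$ from Theorem \ref{T1} at large times, and relative to $p_*$ before. Then $\int_s^{s+1}(H_w+D_w)\le Ce^{-2\nu s}$ for all $s\ge0$.

For large $t$ and $0\le s\le t$, put $r=e^{(1+\delta)t}$, $\varrho=re^{-s}\ge e^{\delta t}$ and $\zeta=1-\chi_\varrho$. On the annulus $A=\{\varrho\le|x|\le2\varrho\}$ the reference pressure equals $p_*$. By \eqref{fen2} and Lemma \ref{L:big},
\[
\int_A\left(\varrho^2v+y^4+v^m|\grad^2q|^2\right)\le CF,\qquad F=\varrho^{2-2\Lambda'}(H_w+D_w)+e^{-\varrho^2/4}.
\]
Since $v^m=v^{2/3}y^{4/3}$, H\"older's inequality gives $\int_Av^m\le C\varrho^{-4/3}F$. Because $\partial_s\zeta=x\cdot\grad\zeta$, the drift in \eqref{v} cancels, and
\[
\left|\frac d{ds}\int\zeta v\right|\le C\varrho^{-2}\int_Av^m\left(1+|\grad^2q|\right)\le C\varrho^{-8/3}F .
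\]
The integral over $[0,t]$ is at most $Ce^{-2\delta t/3}r^{-2\Lambda'}e^{2(\Lambda'-\nu)t}$. This is $o(r^{-2\Lambda})$ if $\nu$ and $\Lambda'$ are close enough to $\Lambda$. Initially, $\int\zeta v_0\ge cr^{-2\Lambda}$. Hence $v(t)$ has mass at least $ce^{-2\Lambda(1+\delta)t}$ outside $B_t$. By \eqref{L1}, a lower bound of the same form holds for the entropy relative to any reference pressure. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If all $c_j$ vanish, Theorem \ref{T1} gives the first alternative. Otherwise let $\mu$ be the smallest eigenvalue with a nonzero coefficient, let $\psi=\sum_{\mu_j=\mu}c_j\psi_j$, and take $\Lambda>\mu$. Then $\bar p-p_*=\chi_te^{-\mu t}\psi+\Ot(e^{-\mu't})$ for some $\mu'>\mu$. It follows that $e^{\mu t}(\bar v-v_*)\to\omega\psi$ in $L^1$. For $m=1$ this is dominated convergence, and for $m>1$ it follows from \eqref{omega} and Scheff\'e's lemma. Both limits now follow from \eqref{main}, \eqref{three} and \eqref{omega}. Every pair occurs by Theorem \ref{T2}(a).

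The eigenfunctions with $\mu_j=1$ are linear. By \eqref{update}, \eqref{main} and \eqref{fen2}, their coefficients are $c_j=\lim e^t\int\psi_jv$, which is zero for centered data. The next eigenvalue is $\mu_{20}=2+2/\kappa$ if $N\ge2$, and $\mu_{01}=2\kappa+2$ if $N=1$.
\end{proof}

\section*{Appendix: The chain rule and the existence of weak solutions}

\begin{prop}\label{P:chain}
For every weak solution and every $w\in C_c^\infty(\R^N)$, the function $\int we(v)$ is locally absolutely continuous on $[t_0,\infty)$. Its derivative is $\langle\partial_tv,wp\rangle$, as defined by the first line of \eqref{weak} and the Leibniz rule.
\end{prop}

\begin{proof}
Let $F=v^m\B\grad^2p$. The first step uses only the following facts, on bounded time intervals: $v=y^s$ with $0<s\le4$, $y^2\in L^2(H^2)$, $F\in L^1$, and $|F|\le(1+y^2)\Gamma$ with $\Gamma\in L^2$.

{\em Step 1: renormalization.} Let $\beta$ be smooth, with $\beta'$ supported in $[\delta,1/\delta]$, and let $\mathcal B(v)=\int_0^v\beta$. We claim that
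\begin{equation}\label{ren}
\frac d{dt}\int w\mathcal B(v)=-\int F:\grad^2(w\beta(v))+\int\left(Nwv\beta(v)-\mathcal B(v)\dv(wx)\right).
\end{equation}
Let $\mathsf k$ be the probability density proportional to $\exp(-\sqrt{1+|x|^2})$, and let $[f]=f*\mathsf k_\eps$ be the mollification at scale $\eps$. We use two properties of this kernel. It satisfies $|\grad^i\mathsf k|\le C\mathsf k$ for $i=1,2$, and, being log-concave, it satisfies the $L^4$ Poincar\'e inequality.

Mollify \eqref{v} and multiply by $w\beta([v])$. The commutator from the drift is $v*\dv(x\mathsf k_\eps)$. It tends to zero in $L^1$ because the kernel has mean zero. It remains to pass to the limit in the products of $[F]$ with the first and second derivatives of $\beta([v])$. Put
\[
\Xi=1+\Gamma^2+|\grad^2(y^2)|^2+|\grad y|^4,\qquad X=\eps^4[|\grad y|^4].
\]
Consider a point where $\delta\le[v]\le1/\delta$, and let $y_0$ be the value of $[y]$ there. Poincar\'e's inequality gives $[|y-y_0|^4]\le CX$. The set $\{v\le2/\delta\}$ carries at least half of the mass of the kernel, so $[y^4]\le C(1+X)$. Hence $|[F]|\le C(1+X)^{1/2}[\Xi]^{1/2}$. We assert that
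\begin{equation}\label{dom}
|[F]|\left(1+|\grad[v]|^2+|\grad^2[v]|\right)\le C[\Xi].
\end{equation}
Let $X_0>0$ be a small constant. If $X\ge X_0$, then \eqref{dom} follows from $|\grad^i[v]|\le C\eps^{-i}$ and $\eps^{-2}X^{1/2}\le[\Xi]^{1/2}$.

If $X<X_0$, then $y_0$ lies in a fixed compact subinterval of $(0,\infty)$, since $\delta^{1/s}\le[y^4]^{1/4}\le y_0+CX^{1/4}$. Split $v=\Phi(y)+\Psi(y)$, where $\Phi\in C_c^\infty(0,\infty)$ and $\Psi$ vanishes near that interval. Then $|\Psi(y)|\le C|y-y_0|^4$, and so $|\grad^i[\Psi(y)]|\le C\eps^{-i}X$. Moreover, $|\grad\Phi(y)|^2+|\grad^2\Phi(y)|\le C\Xi^{1/2}$. This proves \eqref{dom}.

At almost every point $X=O(\eps^4)$, so the same splitting shows that $\grad^i\beta([v])\to\grad^i\beta(v)$ almost everywhere. Since $[\Xi]\to\Xi$ in $L^1_{\rm loc}$, dominated convergence proves \eqref{ren}, integrated between any two times.

{\em Step 2: removal of the truncation.} Take $\beta'=e''\vartheta_\delta$ and $\beta(1)=e'(1)$. Then $|\beta(v)|\le C+|p|$ and $|\grad\beta(v)|\le|\grad p|$, and
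\[
v^{m/2}|\grad^2\beta(v)|\le v^{m/2}|\grad^2p|+C|\grad y|^2 .
\]
Also $v^mp^2$ is locally integrable in space-time, by Lemma \ref{L:big}. So we may let $\delta\downarrow0$ in \eqref{ren}. Since $e(v)=vp-v^m$, the last integral tends to $-\int vx\cdot\grad(wp)$.
\end{proof}

\begin{prop}\label{P:ex}
To every $v_0\ge0$ with $H(v_0|p_*)<\infty$ one can assign functions $v_n[v_0]$ on $[t_0,\infty)$, $n\ge1$, with the following properties.

{\rm(i)} For each $n$, $v_n[v_0](t)\in L^1$ depends continuously on $t$ and on $v_0\in L^1$.

{\rm(ii)} Suppose that $v_0^n\to v_0$ in $L^1$ and that $H(v_0^n|p_*)$ is bounded. Then a subsequence of $v_n[v_0^n]$ converges weakly in $L^1$, locally uniformly in time, to a weak solution with datum $v_0$.

The same holds along any sequence of indices $n\to\infty$.
\end{prop}

\begin{proof}
The substitution $v(t_0+t,x)=e^{Nt}u(\alpha(e^{t/\alpha}-1),e^tx)$ removes the drift from \eqref{v} and preserves the class of solutions. We therefore solve $\partial_su+\grad^2:(u^m\B\grad^2p)=0$ with $p=e'(u)$.

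Let $\zeta_1,\zeta_2,\ldots\in C_c^\infty$ be dense in $C_c^\infty$ for the $C^2$ norm. For $\xi\in\R^n$, put $p=p_*+\sum_{i\le n}\xi_i\zeta_i$ and $u=g(p)$, and define
\[
\Phi(\xi)=\int\left(g(p)^m-v_*^m\right)+\frac{|\xi|^2}{2n},\qquad U_i=\partial_i\Phi=\int u\zeta_i+\frac{\xi_i}n .
\]
The function $\Phi$ is $C^1$ and strongly convex, so $\xi$ is a Lipschitz function of $U\in\R^n$. Since $g^m$ is $C^1$, the system
\[
\dot U_i=-\int u^m\,\B\grad^2p:\grad^2\zeta_i,\qquad U_i(0)=\int v_0\zeta_i
\]
has a locally Lipschitz right side. The Legendre transform of $\Phi$ satisfies $\Phi^*(U)=H(u|p_*)+|\xi|^2/(2n)$. By Fenchel's inequality, $\Phi^*(U(0))\le H(v_0|p_*)$. Moreover,
\[
\frac d{ds}\Phi^*(U)=-\int u^m\,\B\grad^2p:(\grad^2p+I)\le-\frac12\int u^m\,\B\grad^2p:\grad^2p+C(1+\Phi^*(U)).
\]
So the solution $u_n$ is global and depends continuously on the datum, which proves (i).

On bounded time intervals, $H(u_n|p_*)$, $|\xi|^2/n$ and $\iint u_n^m|\grad^2p_n|^2$ are bounded uniformly in $n$. As $p_n$ is smooth, \eqref{bernis} holds with $W=1$ and any $L>0$, and we let $L\downarrow0$. With \eqref{y} and \eqref{cube}, this bounds $y_n$ in $L^4(W^{1,4})$ and $y_n^2$ in $L^2(H^2)$.

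Each $U_i$ is equicontinuous in time, $\xi_i/n\to0$, and the $u_n(s)$ are equi-integrable and tight. Hence a subsequence converges weakly in $L^1$, locally uniformly in $s$, to some $u$ with $u(0)=v_0$ and locally bounded entropy. The bound on $\grad y_n$ and equi-integrability make spatial translations equicontinuous in $L^1_{\rm loc}$ of space-time. Thus $u_n\to u$ strongly in $L^1_{\rm loc}$ and, along a subsequence, almost everywhere.

By interpolation, $\grad(y_n^2)\to\grad(y^2)$ in $L^1_{\rm loc}$, so we may assume that $\grad y_n\to\grad y$ almost everywhere on $\{u>0\}$. By \eqref{y}, $u_n^{m/2}\grad^2p_n$ then converges weakly in $L^2$ to a limit that equals $u^{m/2}\grad^2p$ on $\{u>0\}$. Also $u_n^{m/2}\to u^{m/2}$ in $L^2_{\rm loc}$, since $m=1$ or $m<3m-2$. The fluxes therefore converge, and $u$ is a weak solution.
\end{proof}

Finally, we compare our class of solutions with that of \cite{MMS}. For $1\le m\le3/2$, the solutions constructed there are continuous in $L^1$, have locally bounded second moments, and satisfy $v^{m-1/2}\in L^2_{\rm loc}([0,\infty);H^2)$. Their weak formulation agrees with \eqref{v}: both are continuous quadratic expressions in $v^{m-1/2}\in H^2$, and they coincide for smooth positive functions. For $m=1$ this regularity is ours, and the entropy is bounded in \cite{MMS}.

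\begin{lemma}\label{L:MMS}
For $1<m\le3/2$, every solution with these properties and with $H(v_0|p_*)<\infty$ is a weak solution in the sense of Subsection \ref{S:res}.
\end{lemma}

\begin{proof}
Step 1 of the proof of Proposition \ref{P:chain} applies with $v^{(2m-1)/4}$ in place of $y$. Let $\vartheta=(1+v/L)^{1-m}$ and $a=-v\vartheta'/\vartheta\in[0,m-1]$. Put $A=v^{m/2}\grad^2p$ and $\xi=v^{(2-m)/4}\grad p$. Since $v^{m-1}\vartheta$ is bounded, $\vartheta(|A|^2+|\xi|^4)$ is integrable. As in Step 2, \eqref{ren} then extends to $\beta(v)=\int_0^ve''\vartheta$ and to $w=1$.

To $\kappa F:\grad^2\beta(v)$ add $\frac{m-1}{2m}\dv(v\vartheta|\grad p|^2\grad p)$, which integrates to zero. The sum is $\vartheta$ times
\[
|A|^2+(m-1)(\tr A)^2+\tfrac{m-1-a}mA\xi\cdot\xi+\tfrac{(m-1)(1-2a)}{2m}|\xi|^2\tr A+\tfrac{(m-1)(1-a)}{2m^2}|\xi|^4 .
\]
This is at least $c(|A|^2+|\xi|^4)$, by Young's inequality and
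\[
\tfrac{(m-1)^2}{4m^2}+\tfrac{m-1}{16m^2}<\tfrac{m-1}{4m^2}\le\tfrac{(m-1)(1-a)}{2m^2}.
\]
Moreover $v\beta-\mathcal B\le(m-1)\mathcal B$ and $\mathcal B\le e$. Gronwall's lemma now bounds $\int\mathcal B(v)$ and $\iint\vartheta(|A|^2+|\xi|^4)$ uniformly in $L$. Let $L\to\infty$ and use \eqref{y} and \eqref{cube}.
\end{proof}

\end{document}
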